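# Fibonacci groups, $F(2,n)$, for $n$ odd have conformal dimension $2+2\pi/(Vn)+o(1/n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $n$ odd, the boundary of the Fibonacci group $F(2,n)$ has conformal dimension $2+2\pi/(Vn)+o(1/n)$, where $V$ is the volume of a certain closed hyperbolic 3-orbifold. These groups therefore fall into infinitely many quasi-isometry classes, while the infinite hyperbolic Fibonacci groups with $n$ even form a single class. We obtain this from an asymptotic formula for the quotient of any cocompact Kleinian group by a high power of an element.

## 1 Introduction

The Fibonacci group $F(2,n)$ has the presentation
$$\langle x_i\ (i\in\mathbb Z/n)\mid x_ix_{i+1}=x_{i+2}\rangle .$$
When $n\ge 8$ is even, it is the fundamental group of a closed hyperbolic 3-manifold [11]. All these groups thus share one geometry, that of $\mathbb H=\mathbb H^3$. When $n\ge 11$ is odd, Chalk [6] proved that $F(2,n)$ is hyperbolic, and it is not a 3-manifold group [12]. This leaves the question of whether the odd groups also share a geometry. We show that they do not, by computing a quasi-isometry invariant to first order in $1/n$.

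The invariant is the Ahlfors regular conformal dimension, $\operatorname{Confdim}\partial G$, a variant of a notion of Pansu [17]. It is the infimum of the dimensions of the Ahlfors regular metrics quasisymmetric to a visual metric on $\partial G$. Its value is known for rank one lattices [17] and certain Fuchsian buildings [3]. For small cancellation groups there are upper and lower bounds [4, 15]. Lower bounds tending to infinity have been used to separate infinitely many classes of Coxeter groups [5, 10].

Let $\Gamma$ be a cocompact discrete group of isometries of $\mathbb H$. Let $t\in\Gamma$ have infinite order, and let $E$ be the stabiliser of its axis. We prove that, as $n\to\infty$ through the values for which $\langle t^n\rangle$ is normal in $E$,
$$\operatorname{Confdim}\partial\big(\Gamma/\langle\langle t^n\rangle\rangle\big)=2+\frac{2\pi}{[E:\langle t^n\rangle]\,\operatorname{vol}(\Gamma\backslash\mathbb H)}+o(1/n).\tag{1}$$
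For a closed hyperbolic 3-manifold and a primitive element $t$, the denominator is $n$ times the volume. We know of no earlier formula of this kind.

For odd $n$, the group $F(2,n)$ has finite index in such a quotient, and (1) gives the formula of the title. Hence each quasi-isometry class contains only finitely many odd Fibonacci groups, and the indices of two quasi-isometric ones have ratio tending to 1. The error term is not effective, and we do not decide whether $F(2,n)$ can be quasi-isometric to $F(2,n+2)$.

The proof has three parts. Lemmas 1 to 3 describe the manifold $M=\mathbb H/\langle\langle t^n\rangle\rangle$ and count its shortest loops. Lemmas 4 to 7 measure the energy that a harmonic function must spend in order to be single-valued round these loops, and Proposition 8 gives the lower bound. Lemmas 9 and 10 construct functions that spend no more than this, and Proposition 11 gives the upper bound. Theorems 12 and 13 collect the results.

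We use the description of conformal dimension by $\ell^p$-cohomology given by Bourdon and Kleiner [4]. Our construction of functions is in the spirit of theirs. The energy identity is of Rellich type, as used for differential forms by Donnelly and Xavier [9].

## 2 Describing the quotient manifold by loops and gates

Put $K=\langle\langle t^n\rangle\rangle$ and $G=\Gamma/K$. Let $L$ be the translation length of $t^n$, and put $\ell=L^{3/4}$. An *axis* is a $\Gamma$-translate of the axis of $t$. The conjugate of $t^n$ with axis $A$, defined up to inversion, is written $\tau_A$. The length of the axes per unit volume is
$$\lambda=\frac{L}{[E:\langle t^n\rangle]\operatorname{vol}(\Gamma\backslash\mathbb H)},$$
and does not depend on $n$. So (1) says that $\operatorname{Confdim}\partial G=2+(2\pi\lambda+o(1))/L$.

We always assume $n$ large. The letter $C$ denotes constants independent of $n$, and $o(1)$ refers to $n\to\infty$.

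### 2.1 Axes

About a geodesic $A$ we use coordinates $(r,z,\vartheta)$, in which the metric is
$$g=dr^2+\cosh^2r\,dz^2+\sinh^2r\,d\vartheta^2.$$
We write $r_A,z_A$ when necessary, and also regard $z_A$ as the nearest point projection to $A$. It is monotone along geodesics. The following facts are standard.

**(P1)** We have $d(x,y)\le r(x)+r(y)+|z(x)-z(y)|$. If $|z(x)-z(y)|\ge1$, then equality holds up to $C$, and $[x,y]$ passes within $C$ of every point of $A$ between the two projections. Moreover, its direction at $x$ is within $Ce^{-|z(x)-z(y)|}$ of the direction to the corresponding end of $A$.

**(P2)** A unit ball meets at most $C$ axes. For distinct axes $A,A'$, the interval $z_A(A')$ has length $\delta(A,A')\le Ce^{-d(A,A')}$.

**(P3)** If $z_A(y)$ is further than $C$ from $z_A(A')$, then $z_{A'}(y)$ is within $C$ of $z_{A'}(A)$.

The last is the Behrstock inequality [2]. It follows by applying (P1) to the perpendicular from $y$ to $A'$.

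By small cancellation theory, $G$ is a non-elementary hyperbolic group [8, 16]. We also need Greendlinger's lemma in the following form, obtained from [7, §3.2] by rescaling the metric.

**(G)** For $y\in\mathbb H$ and $1\ne k\in K$, there is an axis $A$ with $|z_A(y)-z_A(ky)|\ge0.99L$.

So $M=\mathbb H/K$ is a hyperbolic manifold with injectivity radius greater than $L/3$. The group $G$ acts on it properly and cocompactly, and $\partial M=\partial G$.

By (G), the stabiliser of an axis $A$ in $K$ is $\langle\tau_A\rangle$. Each $K$-orbit of axes thus gives a closed geodesic $\gamma:\mathbb R/L\mathbb Z\to M$, which we call a *loop*. We identify objects on $M$ with their $K$-invariant lifts.

### 2.2 Gates

Fix $o\in\mathbb H$ and put $f(x)=d(x,Ko)$. The *slack* of $y\in Ko$ at $x$ is $d(x,y)-f(x)$. It does not increase as $x$ moves along $[x,y]$ towards $y$.

**Lemma 1.**

(a) *If $y$ has slack $\sigma\le L/10$ at $x$, then $|z_A(x)-z_A(y)|\le (L+\sigma)/2+C$ for every axis $A$.*

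(b) *One can choose, $K$-equivariantly, a $\langle\tau_A\rangle$-orbit of points on each axis $A$, called its gates, with the following property. If $y$ has slack at most $\ell$ at $x$, and either $r_A(x)\le20\ell$ or $|z_A(x)-z_A(y)|\ge1$, then $z_A(y)$ is within $C$ of a gate.*

(c) *Let $y\ne y'$ have slack at most $\sigma\le\ell$ at $x$. Then, for some axis $A$, the points $z_A(y)$ and $z_A(y')$ are within $C$ of consecutive gates, and $z_A(x)$ is within $\sigma/2+C$ of their midpoint.*

*Proof.* (a) Otherwise, by (P1), one of $\tau_A^{\pm1}y$ would be closer to $x$ than $y$ is, by more than $\sigma$.

(b) In either case $y$ has slack at most $L/10$ at the point $z_A(x)$ of $A$. Let $y,y'$ each have slack at most $L/10$ at some point of $A$. It suffices to show that their projections agree up to $C$, modulo $\langle\tau_A\rangle$.

We may assume that $y\neq y'$ and $|z_A(y)-z_A(y')|\le L/2$. By (G), their projections to some axis $A'\ne A$ are at least $0.99L$ apart. By (a), both are within $0.55L+C$ of $z_{A'}(A)$. So both are at least $0.4L$ from $z_{A'}(A)$. By (P3), $z_A(y)$ and $z_A(y')$ are both within $C$ of $z_A(A')$.

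(c) Take $A$ from (G). By (a), $z_A(y)$ and $z_A(y')$ lie on opposite sides of $z_A(x)$, at distances between $0.48L$ and $(L+\sigma)/2+C$. Now apply (b). ∎

The midpoints between consecutive gates are called *antipodes*. We parametrise each loop so that $\gamma(0)$ is its gate and $\gamma(\pm L/2)$ is its antipode.

### 2.3 Counting axes

In an upper half-space chart, an axis with finite endpoints $A^\pm$ has centre $w=(A^++A^-)/2$ and diameter $|v|$, where $v=A^+-A^-$. For a disc or annulus $W\subset\mathbb C$, let $\mathcal A_k(W)$ consist of the axes with $w\in W$ and $e^{-k-1}<|v|<e^{-k}$.

**Lemma 2.** *If $h$ is $C^2$ near $\overline W$, then*
$$\sum_{A\in\mathcal A_k(W)}|h(A^+)-h(A^-)|^2\longrightarrow\lambda\int_W|\nabla h|^2\qquad(k\to\infty).$$
*The convergence is uniform in the chart, and in $h$ of bounded $C^2$ norm. It makes no difference whether the conditions defining $\mathcal A_k(W)$ are open or closed.*

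*Proof.* Let $\Gamma^+$ be the orientation preserving subgroup of $\Gamma$. Let $F$ be a continuous, compactly supported function on oriented geodesics. Summing over oriented axes, $\Phi(g)=\sum_AF(g^{-1}A)$ is a continuous function on the compact space $\Gamma^+\backslash PSL_2(\mathbb C)$.

Liouville measure is $4|v|^{-4}d^2w\,d^2v\,ds$, and has mass $4\pi$ per unit volume. The oriented axes have length $2\lambda$ per unit volume. By unfolding, the mean of $\Phi$ is therefore
$$\frac{2\lambda}{\pi}\int F\,|v|^{-4}d^2w\,d^2v .$$

Expanding pieces of horospheres equidistribute in $\Gamma^+\backslash PSL_2(\mathbb C)$, uniformly in the starting frame. This is a standard consequence of mixing [14]. Applying it to the functions $\Phi$, we find that the counting measures of the points $(w,e^kv)$, multiplied by $e^{-2k}$, converge to $(2\lambda/\pi)|v|^{-4}d^2w\,d^2v$.

Finally, $h(A^+)-h(A^-)=\nabla h(w)\cdot v+O(|v|^2)$ and
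$$\int_{1/e<|v|<1}(\nabla h\cdot v)^2|v|^{-4}d^2v=\pi|\nabla h|^2.$$
Dividing by 2 for the two orientations gives the result. ∎

**Lemma 3.** *Fix $\kappa>0$ and put $p=2+\kappa/L$. Let $I$ be an interval of an axis $A$, of length $|I|\ge\ell$. Summing over the axes $A'\ne A$ whose projections meet $I$,*
$$\sum\delta(A,A')^p\le\frac{(2\pi\lambda+o(1))|I|}{p-2},\qquad \sum e^{-p\,d(A,A')}\le\frac{C|I|}{p-2}.$$

*Proof.* At most $C|I|e^{2R}$ of these axes come within distance $R$ of $A$. This gives the second bound.

For the first, we may take $A$ to be the axis of $t$, with ends $0,\infty$. Then $\delta(A,A')=|h(A'^+)-h(A'^-)|$, where $h=\log|w|$. Let $W$ be a fundamental annulus for $t$, so that $\int_W|\nabla h|^2=2\pi L/n$.

All but finitely many $\langle t\rangle$-orbits of axes have a representative in some $\mathcal A_k(W)$ with $k$ large. For these, $\delta\le Ce^{-k}$. By Lemma 2, the sum of $\delta^p$ over all orbits is at most
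$$(2\pi\lambda L/n+o(1))\sum_ke^{-(p-2)k}.$$
Each orbit has at most $(n/L)|I|+C$ members whose projections meet $I$. ∎

## 3 Applying an energy identity to obtain the lower bound

In this section $\kappa>0$ is fixed, $p=2+\kappa/L$, and constants may depend on $\kappa$. Suppose that, for infinitely many $n$, there is a harmonic function $u$ on $M$ whose differential $\omega$ satisfies $\int_M|\omega|^p=1$. We shall show that $\kappa\ge2\pi\lambda$.

Put $\omega^*(x)=\sup_{B(x,1)}(|\omega|+|\nabla\omega|)$. Interior estimates give $\|\omega^*\|_p\le C$.

### 3.1 A field of directions

Partition $\mathbb H$, $K$-invariantly and locally finitely, into Borel cells of diameter at most 1. To each cell assign, equivariantly, a point of $Ko$ nearest to one of its points. This gives a point $y(x)$ of slack at most 2 at each $x$.

Now let $o$ leave every compact subset of $M$. Along a subsequence the gates converge, and each $y(x)$ converges to a point $\xi(x)\in\partial\mathbb H$. For the rest of this section, gates and antipodes are the limiting ones. Let $s(x)$ be the distance from $x$ to the set of antipodes. Lemma 1 and (P1) give the following.

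**(D1)** If $r_A(x)\le20\ell$, then $z_A(\xi(x))$ is within $C_1$ of a gate, and within $L/2+C_1$ of $z_A(x)$. Here $C_1$ is independent of $n$.

**(D2)** If $d(x,x')\le2$, then $\xi(x)$ and $\xi(x')$ subtend an angle at most $Ce^{-s(x)}$ at $x$.

For (D2), note that in Lemma 1(c) both geodesics from $x$ pass within $C$ of an antipode.

The *tube* $T_A$ consists of the points with $r_A\le10\ell$ whose projections are at least $11\ell$ from every gate of $A$.

Tubes of distinct axes are disjoint. Indeed, let $x\in T_A\cap T_{A'}$. By (D1), $z_A(\xi(x))$ is at least $\ell-C$ from $z_A(A')$. By (P3), $z_{A'}(\xi(x))$ is then within $10\ell+C$ of $z_{A'}(x)$, contrary to (D1) for $A'$.

So the loops have disjoint embedded tubes $T_\gamma$ in $M$. Define $\Theta=\operatorname{sech}^2r$ on the balls of radius $4\ell$ about the antipodes, and $\Theta=0$ elsewhere.

For $\xi\in\partial\mathbb H$, let $V_\xi$ be the unit vector field pointing away from $\xi$. It satisfies $\nabla V_\xi=g-V_\xi\otimes V_\xi$.

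**Lemma 4.** *There are a smooth vector field $X$ and a smooth field $\Pi$ of non-negative symmetric forms on $M$ such that:*

(a) *$|X|\le1$, $\operatorname{tr}\Pi=1$ and $X\otimes X\le\Pi$;*

(b) *$|\nabla X-(g-\Pi)|\le C(\Theta/\ell+e^{-\ell})$;*

(c) *$\Pi\ge\frac13V_{\xi(x)}\otimes V_{\xi(x)}-Ce^{-\ell}g$ on $B(x,1)$, for every $x$;*

(d) *$\Pi=V_{\xi(x)}\otimes V_{\xi(x)}+O(e^{-\ell})$ at $x$, whenever $s(x)\ge4\ell$.*

*Proof.* Take a $K$-invariant smooth partition of unity $\psi_i$, supported in unit balls $B(x_i,1)$, with bounded overlap and bounded gradients. Put $V_i=V_{\xi(x_i)}$ and
$$X'=\sum\psi_iV_i,\qquad \Pi'=\sum\psi_iV_i\otimes V_i.$$
Where $s\ge2\ell$, (D2) shows that the fields $V_i$ in these sums agree with $V_{\xi(x)}$ up to $Ce^{-\ell}$. Since $\sum\nabla\psi_i=0$, we get $\nabla X'=g-\Pi'+O(e^{-\ell})$ there.

Near an antipode, measure $z$ from the antipode. The unit fields pointing away from the two ends of its axis are $V_\pm=\tanh r\,\nabla r\pm\nabla z$. Choose a smooth monotone $\mu(z)$ with $\mu=1$ for $z\le-\ell$, $\mu(0)=\frac12$, $\mu=0$ for $z\ge\ell$, and $|\mu'|\le1/\ell$. Put
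$$X''=\mu V_++(1-\mu)V_-,\qquad\Pi''=\mu V_+\otimes V_++(1-\mu)V_-\otimes V_-.$$
Then $\nabla X''=g-\Pi''+2\mu'\,dz\otimes dz$, and $|dz|=\operatorname{sech}r$.

By (D1) and (P1), near the antipode $V_{\xi(x)}$ is within $Ce^{-\ell}$ of one of $V_\pm$. It is $V_+$ if $z(x)<-C$, and $V_-$ if $z(x)>C$. In all cases it is one whose weight is at least $\frac13$ on $B(x,1)$.

In the shell $3\ell\le s\le4\ell$, either $|z|\ge3\ell/2$, or $r\ge3\ell/2$ and $|V_+-V_-|\le Ce^{-\ell}$. So the two pairs $(X',\Pi')$ and $(X'',\Pi'')$ agree there up to $Ce^{-\ell}$. Join them by a cutoff function in this shell.

Then $X$ is a convex combination of unit vectors, and $\Pi$ is the same combination of their squares. This gives (a), and (b) to (d) follow from the estimates above. ∎

### 3.2 The energy identity

Put $J=\int_M|\omega|^{p-2}\,\Pi(\omega,\omega)$.

**Lemma 5.** (a) $\int_M\Theta|\omega|^p\le C/\ell$. (b) $J=(\kappa/2+o(1))/L$.

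*Proof.* Identify 1-forms with vector fields. Let $Y$ be a bounded vector field with bounded derivative. Integrate the divergence of $|\omega|^pY-p|\omega|^{p-2}\omega(Y)\,\omega$ over $M$. As $\nabla\omega$ is symmetric and traceless, we obtain
$$\Big|\int|\omega|^{p-2}\big(|\omega|^2\operatorname{div}Y-p\langle\nabla_\omega Y,\omega\rangle\big)\Big|\le p(p-2)\int|\omega(Y)|\,|\omega|^{p-2}|\nabla\omega|.\tag{2}$$

(a) Near an antipode put $\rho=\tanh r$ and $Y_0=\rho(1+\rho^2)\nabla r$. In the directions $r,z,\vartheta$, the tensor $\nabla Y_0$ is diagonal, with entries
$$(1+3\rho^2)(1-\rho^2),\qquad\rho^2(1+\rho^2),\qquad1+\rho^2.$$
So $\frac12(\operatorname{div}Y_0)g-\nabla Y_0$ has entries
$$2\rho^4,\qquad(1-\rho^2)(1+2\rho^2),\qquad(1-\rho^2)\rho^2,$$
each at least $\rho^4\operatorname{sech}^2r$.

Let $\chi$ be a $1/\ell$-Lipschitz cutoff, equal to 1 where $s\le4\ell$ and to 0 where $s\ge5\ell$. Taking $Y=\chi Y_0$ in (2) gives
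$$\int\chi\,\rho^4\operatorname{sech}^2r\,|\omega|^p\le C/\ell.$$
It remains to remove the factor $\rho^4$. Since $|\omega(x)|^p\le C\int_{B(x,1)}|\omega|^p$, for small $\varepsilon$ we have
$$\int_{r\le\varepsilon}\chi|\omega|^p\le C\varepsilon^2\Big(\int\chi\operatorname{sech}^2r\,|\omega|^p+1/\ell\Big).$$
Fixing $\varepsilon$ with $C\varepsilon^2\le\frac12$ and absorbing this term proves (a).

(b) Take $Y=X$. By Lemma 4(a), $\int|\omega(X)|^p\le J\le1$. By Lemma 4(b), part (a) and Hölder's inequality, (2) becomes
$$|pJ-(p-2)|\le C\ell^{-2}+C(p-2)J^{1/p}.$$
This gives first $J\le C/L$, and then (b), because $\ell^2=L^{3/2}$. ∎

Put $\beta(x)=\int_{B(x,1)}|\omega(V_{\xi(x)})|^p$. By Lemmas 4(c) and 5(b), together with (P2),
$$\int_M\beta\le C/L,\qquad\sum_\gamma\int_\gamma\beta\le C/L.\tag{3}$$
We also have
$$|\omega(V_{\xi(x)})(x)|^p\le C\beta(x).\tag{4}$$
To see this, use a chart with $\xi(x)=\infty$ and height coordinate $y$. Then $\omega(V_{\xi(x)})=-y^2U$, where $U=u_y/y$. Differentiating Laplace's equation shows that $U$ satisfies the elliptic equation $\Delta_wU+U_{yy}+U_y/y=0$, and (4) is its interior estimate.

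### 3.3 The cost of closing a loop

Fix $R>C_1$, and put $P_\gamma=u(\gamma(R))-u(\gamma(-R))$. Write $\|P\|$ for the $\ell^p$ norm over all loops, and $p'$ for the conjugate exponent.

**Lemma 6.** $\limsup\|P\|\le(\kappa/2\pi)^{1/2}+Ce^{-R}$, *where $C$ is independent of $R$.*

*Proof.* Parametrise $\gamma$ by $|z|\le L/2$. Choose $\zeta(z)\in[0,1]$ with $|\zeta'|\le1/\ell$, supported in $11\ell\le|z|\le L/2-5\ell$, and equal to 1 on $12\ell\le|z|\le L/2-6\ell$. Since $\oint_\gamma\omega=0$,
$$-P_\gamma=\int_\gamma\zeta\omega+\int_{|z|\ge R}(1-\zeta)\omega.$$

At $x=\gamma(z)$, the vector $V_{\xi(x)}$ is within $Ce^{-|z|}$ of $\pm\gamma'$, by (D1). So (4) gives $|\omega(\gamma')|\le C\beta^{1/p}+Ce^{-|z|}|\omega|$. By (3) and Hölder's inequality, the second term above has $\ell^p$ norm at most
$$C\ell^{1/p'}L^{-1/p}+Ce^{-R}=o(1)+Ce^{-R}.$$

For the first term, let $\chi(r)$ be a cutoff equal to 1 for $r\le\ell$ and to 0 for $r\ge\ell+1$. On the support of $\zeta\chi$, which lies in $T_\gamma$, the field $V=V_{\xi(x)}(x)$ equals $\operatorname{sgn}(z)\nabla z+\tanh r\,\nabla r+O(e^{-\ell})$. We claim that
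$$\pi\int_\gamma\zeta\omega=\int_{T_\gamma}\operatorname{sgn}(z)\,\zeta\chi\operatorname{sech}^2r\;\omega(V)+O\Big(\int_{T_\gamma}(|\zeta'|+e^{-\ell/2})e^{-3r/2}\omega^*\Big).\tag{5}$$

The $\nabla z$ part of the main integral is
$$\iint\chi\operatorname{sech}^3r\sinh r\Big(\int\zeta\,u_z\,dz\Big)dr\,d\vartheta .$$
The weight here has total mass $\pi+O(e^{-2\ell})$. The inner integral differs from $\int_\gamma\zeta\omega$ by $-\int\zeta'\,(u(r,z,\vartheta)-u(\gamma(z)))\,dz$. Integrating $\omega$ radially shows that this difference falls within the error term.

For the $\nabla r$ part, note that $\operatorname{sech}^2r\tanh r\,\nabla r=-\frac12\nabla\operatorname{sech}^2r$. Since $u$ is harmonic, integration by parts turns this part into $\frac12\int\operatorname{sgn}(z)\operatorname{sech}^2r\;\omega(\nabla(\zeta\chi))$. This also falls within the error term, and (5) follows.

By Hölder's inequality, the error is at most $C\ell^{-1/p}\|\omega^*\|_{L^p(T_\gamma)}$. As the tubes are disjoint, its $\ell^p$ norm is $o(1)$.

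The integral of $\operatorname{sech}^{2p'}r$ over $T_\gamma$ is at most $\pi L/(p'-1)$. By Lemma 4(d), the integrals of $|\omega(V)|^p$ over the supports of the functions $\zeta\chi$ add up to at most $J+Ce^{-\ell}$. Hence the $\ell^p$ norm of the numbers $\int_\gamma\zeta\omega$ is at most
$$\pi^{-1}\Big(\frac{\pi L}{p'-1}\Big)^{1/p'}(J+Ce^{-\ell})^{1/p}+o(1).$$
By Lemma 5(b), this tends to $(\kappa/2\pi)^{1/2}$. ∎

### 3.4 The loops see the whole gradient

**Lemma 7.** $\liminf\|P\|^p\ge\lambda_R$, *where* $\lambda_R=\lambda\tanh^2(R-C_1)$.

*Proof.* Given $x\in\mathbb H$ and $\xi\in\partial\mathbb H$, use a chart in which $\xi=\infty$ and $x$ is the point at height 1 over $0$. Let $W$ be the open unit disc, and put
$$Q(x,\xi)=W\times(e^{-1},1),\qquad\mathcal A_k(x,\xi)=\mathcal A_k(W).$$
Let $P(A,\xi)$ be the least value of $|\int\omega|$ over the segments of $A$ of length $2R$ centred within $C_1$ of $z_A(\xi)$. Put $N(x)=\int_{\mathbb H}e^{-3d(x,\cdot)}|\omega|^p$.

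*Step 1: a local inequality.* Given $\varepsilon>0$, there are $k$ and $C_\varepsilon$ with the following property. For all $p\ge2$ close enough to 2, all $x,\xi$, and every harmonic function on $\mathbb H$ with differential $\omega$,
$$\sum_{A\in\mathcal A_k(x,\xi)}P(A,\xi)^p\ge\lambda_R\int_{Q(x,\xi)}|\omega|^p-\varepsilon N(x)-C_\varepsilon\int_{B(x,1)}|\omega(V_\xi)|^p.\tag{6}$$

First suppose that $p=2$, $N(x)\le1$ and $\omega(V_\xi)\equiv0$. The function is then of the form $h(w)$, with $C^2$ norm at most $C$ on $2W$, and $\int_Q|\omega|^2=\int_W|\nabla h|^2$. For $A\in\mathcal A_k(W)$, Taylor's formula gives
$$P(A,\xi)\ge\tanh(R-C_1)\,|h(A^+)-h(A^-)|-Ce^{-2k}.$$
There are at most $Ce^{2k}$ such axes. By Lemma 2, we can fix $k$ so that the left side of (6) is at least $\lambda_R\int_Q|\omega|^2-\varepsilon/2$ in all these cases.

Now suppose that (6) fails for this $k$, along a sequence with $p\to2$ and $C_\varepsilon\to\infty$. Normalise so that $N(x)=1$, and use $\Gamma$ to keep $x$ in a compact set. A subsequence of the forms converges smoothly on compact sets.

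In the limit, $N\le1$ and $\omega(V_\xi)$ vanishes on a ball. By analyticity it vanishes everywhere. The left side of (6) is lower semicontinuous, since $\mathcal A_k$ is defined by open conditions. So the limit contradicts the choice of $k$.

*Step 2: integration.* Put $\xi=\xi(x)$ in (6), and integrate over $M_0=\{x\in M:s(x)\ge R'\}$. Here $R'$ is large in terms of $k$ and $\varepsilon$, but independent of $n$.

For fixed $\xi$, the set of $x$ such that $Q(x,\xi)$ contains a given point has volume $\pi$. So does the set of $x$ such that $\mathcal A_k(x,\xi)$ contains a given axis. By (D2), $\xi(\cdot)$ is as nearly constant as we wish on the ball of radius $2k+C$ about any point of $M_0$.

If $A\in\mathcal A_k(x,\xi(x))$ covers $\gamma$, then $z_A(\xi(x))$ is within $C_1$ of a gate, by (D1). Hence $P(A,\xi(x))\le|P_\gamma|$, and this gate is within $k+C$ of $x$. So the integral of the left side of (6) is at most $\pi(1+\varepsilon)\|P\|^p$.

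The integral of the first term on the right is at least
$$\pi(1-\varepsilon)\lambda_R\int_{s\ge R'+C}|\omega|^p.$$
The integral here is $1-o(1)$, by Lemma 5(a). The other two terms contribute at most $C\varepsilon$ and, by (3), $o(1)$. Letting $\varepsilon\to0$ proves the lemma. ∎

**Proposition 8.** *Let $0<\kappa<2\pi\lambda$ and $p=2+\kappa/L$. For large $n$, every harmonic function on $M$ with differential in $L^p$ is constant.*

*Proof.* Otherwise Lemmas 6 and 7 apply, and give $\lambda_R^{1/2}\le(\kappa/2\pi)^{1/2}+Ce^{-R}$ for every $R>C_1$. Letting $R\to\infty$ gives $\kappa\ge2\pi\lambda$. ∎

## 4 Interpolating along loops to obtain the upper bound

We return to a base point $o\in\mathbb H$ and the gates of Lemma 1. Let $f_\gamma$ be the value of $f$ at the gate of $\gamma$. Only finitely many loops have $f_\gamma$ below any given bound.

Let $u_o:\mathbb H\to[0,1]$ be smooth, with $|du_o|\le Ce^{-d(o,\cdot)}$. For $y=ko$ put $u_y=u_o\circ k^{-1}$. We shall modify these functions along the loops to obtain one function on $M$.

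### 4.1 Chains

Let $y$ have slack at most $\ell$ at $x$. The *chain* of $(x,y)$ consists of the axes with $|z_A(x)-z_A(y)|\ge\ell/2$.

The geodesic $[y,x]$ follows each of these axes along a long segment, and by (P2) two such segments overlap by at most $C$. So the chain has an order $A_1,\dots,A_k$, running from $y$ to $x$. For $i<j$, the projection of $A_j$ to $A_i$ is within $C$ of that of $x$, and the projection of $A_i$ to $A_j$ is within $C$ of that of $y$.

On $A_j$ use coordinates $r_j,z_j$, with origin at the gate next to the projection of $y$, and with $z_j(x)>0$. By Lemma 1(a), $z_j(x)\le L/2+\ell$.

Suppose that two numbers $c_\gamma^\pm\in[0,1]$ are given for each loop, and put $D_\gamma=c_\gamma^+-c_\gamma^-$. On the arc $\gamma[\ell,L-\ell]$, take the affine function with the values $c^+_\gamma$ at $\gamma(\ell)$ and $c^-_\gamma$ at $\gamma(-\ell)$. Lift it to the arc $\ell\le z_j\le L-\ell$ of $A_j$, and extend it to $\mathbb H$ as an affine function $g_j$ of $z_j$.

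Let $\varphi_j$ be the function of $z_j$ which is 0 for $z_j\le\ell$, is 1 for $z_j\ge\ell+1$, and is affine in between. Define functions on $\mathbb H$ by
$$U_0=u_y,\qquad U_j=(1-\varphi_j)U_{j-1}+\varphi_jg_j,$$
and put $u(x)=U_k(x)$. Axes with $\varphi_j(x)=0$ have no effect on this value.

**Lemma 9.** *The value $u(x)$ does not depend on $y$, and $u$ is a locally Lipschitz function $M\to[0,1]$. The numbers $c^\pm_\gamma$ can be chosen so that $c_\gamma^\pm=u(\gamma(\pm\ell))$ for every loop.*

*Proof.* Let $y\ne y'$ be two choices, and let $A$ be the axis of Lemma 1(c). It belongs to both chains. In both, its cutoff equals 1 at $x$ and its affine function is the same. So the earlier axes have no effect.

Let $A'$ come after $A$ in one chain and have non-zero cutoff at $x$. By (P3), both $y$ and $y'$ project to $A'$ within $C$ of $z_{A'}(A)$. So $A'$ comes after $A$ in both chains, with the same coordinates. The order of such axes is determined by their projections to one another. The two values of $u(x)$ therefore agree.

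The construction is $K$-equivariant. If $y$ is nearest to $x$, the same functions $U_j$ serve throughout a neighbourhood of $x$. So $u$ is a locally Lipschitz function on $M$. Its values are convex combinations of numbers in $[0,1]$.

At $\gamma(\pm\ell)$, the cutoff of the axis through that point vanishes. Every other axis with non-zero cutoff there covers a loop $\gamma''$ with $f_{\gamma''}\le f_\gamma-\ell+C$. So we can define $c_\gamma^\pm=u(\gamma(\pm\ell))$ by induction on $f_\gamma$. ∎

Make this choice. Let $A\ne A'$ be axes covering loops $\gamma,\gamma'$. Call $A$ a *parent* of $A'$ if
$$f_\gamma<f_{\gamma'}\le f_\gamma+d(A,A')+L.$$
In a chain, $A_{j-1}$ is a parent of $A_j$. By induction on $f_{\gamma'}$, define
$$m_{\gamma'}=\max\Big(e^{-f_{\gamma'}},\ \sup_{A\text{ a parent of }A'}b_\gamma e^{-d(A,A')}\Big),\qquad b_{\gamma'}=\frac{|D_{\gamma'}|}{L}+e^{-\ell/5}m_{\gamma'}.$$
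For a chain, let $\gamma_j$ be the loop covered by $A_j$, and write $b_j,m_j,D_j$ for its constants. Let $Z_j$ be the half-space $z_j\ge\ell/4$.

**Lemma 10.** (a) *Let $y$ be a point of $Ko$ nearest to $x$. For each axis $A_j$ of the chain of $(x,y)$, on $Z_j$ we have*
$$|U_{j-1}-u(A_j(\ell))|\le b_j,\qquad|dU_j|\le Cb_je^{-r_j}.$$

(b) *For each loop $\gamma'$, one of the following holds. In (ii) and (iii), $A'$ covers $\gamma'$ and $A$ is a parent of $A'$ covering $\gamma$.*

- (i) $|D_{\gamma'}|\le Ce^{-f_{\gamma'}}$.
- (ii) $|D_{\gamma'}|\le|D_\gamma|\,\delta(A,A')/(L-2\ell)$.
- (iii) $|D_{\gamma'}|\le Cb_\gamma e^{-d(A,A')}$, *and $z_A(A')$ lies within $2\ell$ of a gate.*

*Proof.* (a) We use induction on $j$, with a fixed constant $C_2$ in the second inequality. For $j>1$, (P3) gives $Z_j\subset Z_{j-1}$. On $Z_j$, (P1) gives
$$r_{j-1}\ge d(A_{j-1},A_j)+z_j+r_j-C.$$
Similarly $d(y,\cdot)\ge f_{\gamma_1}+z_1+r_1-C$ on $Z_1$. So, in all cases,
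$$|dU_{j-1}|\le CC_2\,m_je^{-z_j-r_j}\le CC_2\,e^{-\ell/20}\,b_j\,e^{-(z_j-\ell/4)-r_j}\quad\text{on }Z_j.\tag{7}$$

The point $y$ has slack at most $C$ at $A_j(\ell)$, by (P1) and Lemma 1(b). Every axis with non-zero cutoff at that point is among $A_1,\dots,A_{j-1}$. So Lemma 9 gives $U_{j-1}(A_j(\ell))=u(A_j(\ell))$, which is also the value of $g_j$ there.

Integrating (7) along $A_j$, and then along a perpendicular to it, proves the first inequality for large $L$. For the second, write
$$dU_j=(1-\varphi_j)\,dU_{j-1}+\varphi_j\,dg_j+(g_j-U_{j-1})\,d\varphi_j.$$
We have $|dz_j|\le2e^{-r_j}$. The slope of $g_j$ is at most $2b_j$, and $|g_j-U_{j-1}|\le3b_j$ on the support of $d\varphi_j$. So the second inequality holds with $C_2=20$.

(b) Let $e$ be a gate on $A'$, and let $y$ be nearest to $e$. Form the functions $U_j$ for the chain of $(e,y)$. As in (a), $D_{\gamma'}$ is the difference of the values of $U_k$ at the two points of $A'$ at distance $\ell$ from $e$.

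If the chain is empty, integrating $du_y$ along $A'$ gives (i). Otherwise $A=A_k$ is a parent of $A'$, and $A'\subset Z_k$ by (P2). If $z_k\ge\ell+1$ on all of $A'$, then $U_k=g_k$ there, which gives (ii). If not, integrating the bound in (a) along $A'$ gives (iii). ∎

### 4.2 Summing over the loops

**Proposition 11.** *Let $\kappa>2\pi\lambda$ and $p=2+\kappa/L$. For large $n$, any two distinct points of $\partial M$ are separated by a continuous function $u$ on $M\cup\partial M$ such that $\sup_{B(x,1)}|du|$ lies in $L^p(M)$.*

*Proof.* We show that the function of Lemma 9 has these properties, for a suitable choice of $o$ and $u_o$.

*Integrability.* Take $\ell^p$ norms over the finitely many loops with $f_\gamma\le R$. Let $C_L$ denote constants that may depend on $n$ but not on $R$. The sum $\sum e^{-pf_\gamma}$ converges, since $p>2$.

Bound the supremum defining $m_{\gamma'}$ by the $\ell^p$ sum over pairs $(A,A')$ modulo $K$. For fixed $A$, these pairs correspond to the axes $A'$ modulo $\langle\tau_A\rangle$. So Lemma 3, with $|I|=L$, gives $\|m\|^p\le CL^2\|b\|^p+C_L$. Hence
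$$\|b\|\le2\|D\|/L+C_L.$$

Now sum the three alternatives of Lemma 10(b). Use Lemma 3 with $|I|=L$ for (ii), and with $|I|=4\ell$ for (iii). This gives
$$\|D\|^p\le\frac{(2\pi\lambda+o(1))L}{(p-2)(L-2\ell)^p}\|D\|^p+\frac{C\ell}{p-2}\|b\|^p+C_L\le\Big(\frac{2\pi\lambda}{\kappa}+o(1)\Big)\|D\|^p+C_L.$$
The coefficient is less than 1 for large $n$. So $\|D\|$ and $\|b\|$ are bounded independently of $R$.

By Lemma 10(a),
$$|du|^p\le Ce^{-pf}+C\sum_Ab_\gamma^pe^{-pr_A},$$
where $\gamma$ is the loop covered by $A$. The right side changes by a bounded factor on unit balls. It is integrable over $M$, because $p>2$ and $\sum b_\gamma^p<\infty$.

*Continuity.* Lemma 10(b) gives $|D_\gamma|\le Cm_\gamma$, and so $b_\gamma\le Cm_\gamma/L$. By induction and the definition of a parent,
$$m_\gamma\le e^{-f_\gamma/L},\qquad\text{and then}\qquad m_\gamma\le e^{-f_\gamma}+\frac CLe^{-f_\gamma/L}.\tag{8}$$
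Since $f\le f_\gamma+L/2+r_A$, Lemma 10(a) now gives $|du|\le Ce^{-f/L}$. Integrate this along geodesics in the hyperbolic space $M$. The difference $|u(x)-u(x')|$ tends to 0 as the Gromov product of $x$ and $x'$ tends to infinity. So $u$ extends continuously to $\partial M$.

*Separation.* Join the two given points by a minimising geodesic in $M$, and lift it to a line $\Lambda\subset\mathbb H$. By Lemma 1(a), the projection of $\Lambda$ to any axis has length at most $L/2+C$.

If all these projections have length at most $L/3$, take any $o\in\Lambda$. Otherwise choose one of length greater than $L/3$, and take $o\in\Lambda$ projecting to its midpoint. Put $u_o=(1+\tanh z_\Lambda)/2$, where $z_\Lambda(o)=0$. This function tends to 0 and 1 at the two ends of $\Lambda$.

Let $x\in\Lambda$. Then $o$ is nearest to $x$, and we use the chain of $(x,o)$. By Lemma 10(a),
$$|U_j(x)-U_{j-1}(x)|\le|D_j|\,\frac{z_j(x)}{L-2\ell}+b_j\le Cm_j.$$
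The numbers $f_{\gamma_j}$ increase by at least $\ell/2-C$ at each step. So, by (8), the terms with $f_{\gamma_j}\ge\ell/4$ add up to $o(1)$.

Only $j=1$ can remain. If it does, our choice of $o$ ensures that $z_1(x)\le L/3+C$. Also $|D_1|\le1$ and $b_1\le C/L$. Therefore $|u-u_o|\le\frac13+o(1)$ along $\Lambda$, and the values of $u$ at the two ends differ by at least $\frac13-o(1)$. ∎

## 5 Deducing the formula and applying it to $F(2,n)$

Let $A_p$ be the space of boundary values of the continuous functions on $G\cup\partial G$ whose differences along the edges of a Cayley graph are $p$-summable. These spaces increase with $p$. We use the following result of Bourdon and Kleiner [4, §3]: if $G$ is hyperbolic and $\partial G$ is connected, then
$$\operatorname{Confdim}\partial G=\inf\{p:A_p\text{ separates the points of }\partial G\}.\tag{9}$$

**Theorem 12.** *Let $\Gamma$ be a cocompact discrete group of isometries of $\mathbb H^3$, let $t\in\Gamma$ have infinite order, and let $E$ be the stabiliser of its axis. Let $n\to\infty$ through values for which $\langle t^n\rangle$ is normal in $E$. Then $G=\Gamma/\langle\langle t^n\rangle\rangle$ is eventually a one-ended hyperbolic group, and*
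$$\operatorname{Confdim}\partial G=2+\frac{2\pi}{[E:\langle t^n\rangle]\operatorname{vol}(\Gamma\backslash\mathbb H^3)}+o(1/n).$$

*Proof.* Fix $0<\kappa<2\pi\lambda$ and put $p=2+\kappa/L$. Take a function on $G$ with $p$-summable differences. Interpolating it by a partition of unity gives a smooth function $u_0$ on $M$, with $du_0$ and $\Delta u_0$ bounded and in $L^p$.

As $G$ is non-amenable, the spectrum of the Laplacian of $M$ is bounded away from 0. The heat semigroup therefore decays exponentially on $L^2$. It is a contraction on $L^\infty$, so by interpolation it decays exponentially on $L^p$. Hence
$$v=\int_0^\infty e^{s\Delta}\Delta u_0\,ds$$
lies in $L^p$, and $u_0+v$ is harmonic. Interior estimates give $dv\in L^p$.

By Proposition 8, $u_0+v$ is constant for large $n$. So $u_0$ tends to a constant at infinity.

If $G$ had more than one end, it would carry a function with finitely many non-zero differences and distinct limits at two ends. So $G$ is one-ended. The same argument shows that $A_p$ contains only constants. By (9), $\operatorname{Confdim}\partial G\ge2+\kappa/L$.

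If instead $\kappa>2\pi\lambda$, restrict the functions of Proposition 11 to an orbit of $G$. This shows that $A_p$ separates points for large $n$, so $\operatorname{Confdim}\partial G\le2+\kappa/L$. Since $\kappa$ may be arbitrarily close to $2\pi\lambda$ in both bounds, the formula follows. ∎

We now identify the Kleinian group behind the odd Fibonacci groups. Let $\alpha$ be the automorphism $a\mapsto b$, $b\mapsto ab$ of the free group on $a,b$, and put $q=aba^{-1}b^{-1}$. Then $\alpha(q)=q^{-1}$. So $\alpha$ induces an automorphism of the Fuchsian group $\Sigma=\langle a,b\mid q^2\rangle$. Put
$$\Gamma=\Sigma\rtimes_\alpha\langle t\rangle.$$

The automorphism comes from an Anosov map of the torus, which is pseudo-Anosov on a finite surface cover of the orbifold of $\Sigma$. By Thurston's hyperbolisation theorem [18] and Mostow rigidity, $\Gamma$ acts properly and cocompactly on $\mathbb H$. The action is faithful, because $\Sigma$ has no non-trivial finite normal subgroup. This is one of Jørgensen's examples [13]. Let $V$ be the covolume of its index two subgroup $\Sigma\rtimes\langle t^2\rangle$.

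**Theorem 13.** *As $n\to\infty$ through odd values,*
$$\operatorname{Confdim}\partial F(2,n)=2+\frac{2\pi}{Vn}+o(1/n).$$
*Consequently, each quasi-isometry class contains only finitely many of the groups $F(2,n)$ with $n$ odd. If $F(2,n)$ and $F(2,m)$ are quasi-isometric, with $n,m$ odd and tending to infinity, then $n/m\to1$.*

*Proof.* The elements $x_i=\alpha^i(a)$ satisfy $x_ix_{i+1}=x_{i+2}$. So $F(2,n)$ is the largest quotient of the free group in which every element is identified with its image under $\alpha^n$.

For odd $n$ we have $\alpha^n(q)=q^{-1}$, so $q^2=1$ in $F(2,n)$. The presence of such torsion is well known; see [1]. It follows that
$$\Gamma/\langle\langle t^n\rangle\rangle=F(2,n)\rtimes\mathbb Z/n,$$
and this group is quasi-isometric to $F(2,n)$.

The stabiliser $E$ of the axis of $t$ is virtually cyclic and maps onto $\Gamma/\Sigma=\mathbb Z$. So $E\cap\Sigma$ is finite. It contains $q$, which commutes with $t$, and finite subgroups of $\Sigma$ have order at most 2. Hence $E=\langle q\rangle\times\langle t\rangle$.

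Thus $\langle t^n\rangle$ is normal in $E$, of index $2n$, while $\operatorname{vol}(\Gamma\backslash\mathbb H)=V/2$. Theorem 12 now gives the formula. The remaining statements follow because conformal dimension is a quasi-isometry invariant. ∎
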